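# Non-Asymptotic Chernoff Bound for Composite Quantum Hypotheses and Its Application to Minimax Classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the hypotheses are two families of distributions on a finite set, the minimax testing error decays at the Chernoff information of the closest pair. For families of quantum states this rule is false, and in general only regularized limits and one-sided bounds have been available in its place. In this paper, we find the exponent for two arbitrary sets of $d\times d$ density matrices. It is the height of a mountain pass in the space of $d\times d$ matrices, so it involves a single copy of the system. For invertible states, the corresponding Chernoff coefficient bounds the minimax error from above and from below, up to a polynomial factor, at every sample size. We then obtain the minimax rate of classification among several composite classes and the composite Hoeffding and Stein exponents. For smooth convex hypotheses, we show that the closest pair gives the right exponent exactly when it commutes.

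## 1 Introduction

The minimax error rate of a classification problem is usually found in two steps. One first determines the Bayes error of a test between two fully specified hypotheses. One then shows that unknown parameters cost nothing beyond the hardest pair. Zhou and Li [ZL18] sharpened the first step by showing that the Chernoff coefficient [Che52], with an explicit prefactor, gives the Bayes error up to a constant. They carried out the second step for community detection. They also pointed to quantum information theory as the other active user of Chernoff lower bounds, and we pursue that direction.

For quantum data the first step is understood. The Bayes error between $\rho^{\otimes n}$ and $\sigma^{\otimes n}$ has exponent
$$
D^*(\rho,\sigma)=-\log\inf_{0<\theta<1}\operatorname{tr}\rho^{1-\theta}\sigma^{\theta}
\tag{1}
$$
by [ACM+07, NS09]. Several simple hypotheses were treated in [Li16], and [CL26] gives bounds that are sharp up to constants.

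The second step fails. Suppose that the state is only known to lie in a set $R$ or in a set $S$. For commuting states, the method of types shows that the exponent is the minimum of (1) over $R\times S$. Audenaert and Mosonyi [AM14] conjectured the same for finite sets of quantum states. Mosonyi, Szilágyi and Weiner [MSW22] disproved this with one state in $R$ and two in $S$. To our knowledge, the true exponent has remained unknown outside special cases, such as commuting or pure states and certain group orbits [HMH09]. The following table summarizes the situation.

**Table 1: Comparison with existing results.**

| paper | data | hypotheses | description of the exponent |
|---|---|---|---|
| [ZL18] | classical | simple | exact; error up to a constant |
| [ACM+07, NS09] | quantum | simple | exact, single-copy |
| [BBH21] | quantum | composite i.i.d. | regularized (Stein exponent) |
| [FH25, BRT25] | quantum | convex, closed under tensor products | regularized; [BRT25] decides when one copy suffices |
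| [MSW22, FMVW25] | quantum | composite i.i.d. | single-copy upper bounds |
| this paper | quantum | composite i.i.d., arbitrary | exact, single-copy; error up to a polynomial for invertible states |

Here *regularized* means a limit of optimization problems on $n$ copies as $n\to\infty$.

Our approach turns testing into polynomial approximation. A permutation invariant test splits $(\operatorname{tr}Z)^n$ into two polynomials of a matrix variable $Z$. The two error probabilities measure the sizes of these polynomials on two unions of ellipsoids. We solve this approximation problem by methods of several complex variables.

The contributions of this paper are the following.

1. We give a single-copy formula for the Chernoff exponent of two arbitrary sets of states, with non-asymptotic upper and lower bounds when the states are invertible.
2. We derive the minimax rate for several composite classes, and the Hoeffding, Stein and arbitrarily varying exponents.
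3. We characterize the convex hypotheses that have a least favorable pair. We also show that the geometric mean bounds of [MSW22, FMVW25] are not tight, even for qubits.

Section 2 states the Chernoff bounds and Section 3 their applications. Section 4 works out a qubit example. The proofs are in Sections 5 and 6.

## 2 Non-asymptotic Chernoff upper and lower bounds

### 2.1 General cases

Fix $d\ge2$. A *state* is a positive semidefinite $d\times d$ matrix of trace one. Let $R$ and $S$ be nonempty compact sets of positive semidefinite $d\times d$ matrices. We do not require trace one, so that prior weights can be absorbed into $R$ and $S$.

A *test* is an operator $0\le T\le I$ on $(\mathbb C^d)^{\otimes n}$, and corresponds to accepting $R$. Its two errors and the *minimax error* are
$$
\alpha_n(T)=\max_{\rho\in R}\operatorname{tr}\rho^{\otimes n}(I-T),\qquad
\beta_n(T)=\max_{\sigma\in S}\operatorname{tr}\sigma^{\otimes n}T,\qquad
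e_n(R,S)=\min_T\{\alpha_n(T)+\beta_n(T)\}.
$$

Throughout, $\|\cdot\|$ is the Frobenius norm. We attach to the hypotheses two compact subsets of $\mathbb C^{d\times d}$, each a union of ellipsoids:
$$
\mathcal E_0=\{U\rho^{1/2}:\rho\in R,\ \|U\|\le1\},\qquad
\mathcal E_1=\{\sigma^{1/2}U:\sigma\in S,\ \|U\|\le1\}.
$$
Note that $R$ acts on the right and $S$ on the left. Let $\mathcal E=\mathcal E_0\cup\mathcal E_1$, and let
$$
\hat{\mathcal E}=\Big\{Z:\ |P(Z)|\le\max_{\mathcal E}|P|\text{ for every holomorphic polynomial }P\Big\}
$$
be its polynomial hull. Define
$$
\kappa(R,S)=\sup\Big\{r\ge0:\ \text{a connected subset of }\{Z\in\hat{\mathcal E}:|\operatorname{tr}Z|\ge r\}\text{ meets both }\mathcal E_0\text{ and }\mathcal E_1\Big\}.
\tag{2}
$$
We call $\kappa^2$ the *Chernoff coefficient* of $(R,S)$, and $D^*(R,S)=-2\log\kappa$ its *Chernoff information*. We say that $R$ and $S$ are *faithful* if, for some $c\in(0,1)$,
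$$
c^2I\le\tau\le c^{-2}I\qquad\text{for all }\tau\in R\cup S.
\tag{3}
$$
By compactness, this only says that all their members are invertible.

**Theorem 2.1.**

(a) For all $R$ and $S$,
$$\liminf_{n\to\infty}-\frac1n\log e_n(R,S)=D^*(R,S).$$

(b) Under (3), there is a constant $C$ depending only on $c$ and $d$ such that, for all $n\ge2$,
$$
C^{-1}n^{-4d^2}e^{-nD^*(R,S)}\le e_n(R,S)\le Cn^{d^2+2}e^{-nD^*(R,S)}.
$$

**Remark 1.** Part (a) identifies the best exponent that a sequence of tests can guarantee, with no assumption on ranks, convexity or cardinality. In the faithful case, part (b) shows that the limit exists and is approached at rate $O(\log n/n)$. We do not prove that the limit exists for singular states, and the powers of $n$ in (b) are not optimized.

### 2.2 Description by analytic discs

For faithful hypotheses, (2) can be written without polynomials. Let
$$
a(Z)=\min_{\rho\in R}\|Z\rho^{-1/2}\|,\qquad
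b(Z)=\min_{\sigma\in S}\|\sigma^{-1/2}Z\|,\qquad
h(Z)=\inf\{t>0:Z/t\in\hat{\mathcal E}\}.
$$
Thus $\mathcal E_0=\{a\le1\}$ and $\mathcal E_1=\{b\le1\}$. Write $\mathbb A=\{Z\in\mathbb C^{d\times d}:\operatorname{tr}Z=1\}$. We abbreviate plurisubharmonic to psh.

**Theorem 2.2.** Assume (3). Then $\log h$ is the largest psh function below $\log\min(a,b)$, and
$$
\log h(Z)=\inf_f\frac1{2\pi}\int_0^{2\pi}\log\min\{a(f(e^{it})),\,b(f(e^{it}))\}\,dt.
\tag{4}
$$
The infimum is over matrix-valued $f$, holomorphic near the closed unit disc, with $f(0)=Z$. Moreover,
$$
D^*(R,S)=2\log\ \inf_\gamma\ \max\Big\{a(\gamma(0)),\ \max_{0\le t\le1}h(\gamma(t)),\ b(\gamma(1))\Big\},
\tag{5}
$$
where $\gamma$ ranges over continuous paths $[0,1]\to\mathbb A$.

**Remark 2.** The formula is variational rather than closed, but both of its directions have single-copy certificates. A path, with a disc through each of its points, bounds $D^*$ from above. Any psh function below $\log\min(a,b)$, used in place of $\log h$ in (5), bounds $D^*$ from below.

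### 2.3 An example of a pair of states

Assume (3), and let $\rho\in R$ and $\sigma\in S$ be states. For $\theta\in[0,1]$, put
$$
Q_\theta=\operatorname{tr}\rho^{1-\theta}\sigma^\theta,\qquad
U_\theta=\frac{\sigma^{\theta/2}\rho^{(1-\theta)/2}}{Q_\theta},\qquad
F_\theta(z)=\sigma^{z/2}U_\theta\,\rho^{(1-z)/2}.
\tag{6}
$$
Then $\|U_\theta\|=Q_\theta^{-1/2}$. We have $a(F_\theta(z))\le Q_\theta^{-1/2}$ on the line $\operatorname{Re}z=0$, and $b(F_\theta(z))\le Q_\theta^{-1/2}$ on the line $\operatorname{Re}z=1$. Between these lines $\log h\circ F_\theta$ is bounded and subharmonic. Hence the path
$$
\gamma(\theta)=F_\theta(\theta)=\frac{\sigma^\theta\rho^{1-\theta}}{Q_\theta}\in\mathbb A
\qquad\text{satisfies}\qquad h(\gamma(\theta))\le Q_\theta^{-1/2}.
\tag{7}
$$
Also $a(\gamma(0))\le1$ and $b(\gamma(1))\le1$. So (5) gives
$$
D^*(R,S)\le D^*(\rho,\sigma).
\tag{8}
$$
This is the bound of [NS09]. For commuting states, $\gamma$ is the family of tilted distributions used in [ZL18]. Thus the optimization over $\theta$ in (1) locates the highest point of one particular path.

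**Comparison with existing results.** The bounds of [MSW22, FMVW25] improve (8) by enlarging $S$ with the geometric means
$$\sigma\#_t\sigma'=\sigma^{1/2}(\sigma^{-1/2}\sigma'\sigma^{-1/2})^t\sigma^{1/2},\qquad 0\le t\le1,$$
and likewise for $R$. Formula (4) allows discs whose boundaries visit $R$ and several members of $S$ in any order. Section 4 shows that this freedom is needed.

Several ingredients of our proof are classical. The $\bar\partial$ construction in Section 5.4 and the telescoping series in Section 5.5 adapt the usual proofs of the Bernstein–Walsh–Siciak theorem; see [Lev06]. Lemma 2 is a standard use of the symmetric subspace, as in [CKR09]. Lemma 3 follows Ozawa's proof of the inequality of [ACM+07], given in [JOPP12], with a different kernel. Stronger one-shot bounds of this kind are in [CL26].

## 3 Application to minimax classification

### 3.1 Fundamental limit

Let $R_1,\dots,R_K$ be compact sets of invertible states. A classifier is a family of operators $T_k\ge0$ with $\sum_kT_k=I$. Its optimal error is
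$$
e_n(R_1,\dots,R_K)=\min_{T_1,\dots,T_K}\sum_{k=1}^K\max_{\rho\in R_k}\operatorname{tr}\rho^{\otimes n}(I-T_k).
$$

**Corollary 1 (minimax rate).** Let $D^*=\min_{k\ne l}D^*(R_k,R_l)$. There is a constant $C$ such that, for all $n\ge2$,
$$n^{-C}e^{-nD^*}\le e_n(R_1,\dots,R_K)\le n^Ce^{-nD^*}.$$

So the hardest pair of *classes* determines the rate, as in [ZL18], although the hardest pair of *states* does not. Rescaling the hypotheses gives the asymmetric exponents.

**Corollary 2 (other exponents).** Let $R$ and $S$ be compact sets of states.

(a) (Hoeffding.) There are tests with $\alpha_n\le e^{-nr+o(n)}$ and $\beta_n\le e^{-ns+o(n)}$ if and only if $\kappa(e^rR,e^sS)\le1$.

(b) (Stein.) The supremum of all $s$ for which there are tests with $\alpha_n\to0$ and $\beta_n\le e^{-ns}$ for large $n$ equals $\sup\{s:\kappa(R,e^sS)<1\}$.

(c) (Arbitrarily varying states.) Assume (3). If the $n$ copies may be different members of the true set, the minimax error has exponent $D^*(\operatorname{conv}R,\operatorname{conv}S)$.

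### 3.2 Least favorable pairs

We now ask when (8) is an equality. Let $\rho\ne\sigma$ be invertible states. Then $\theta\mapsto\log Q_\theta$ is strictly convex and vanishes at $0$ and $1$. Let $\theta\in(0,1)$ be its minimizer, and write $Q=Q_\theta=e^{-D^*(\rho,\sigma)}$. For $y\in\mathbb R$, define
$$
G_y=Q^{-1}\rho^{(-\theta+iy)/2}\sigma^\theta\rho^{(-\theta-iy)/2},\qquad
H_y=Q^{-1}\sigma^{(\theta-1+iy)/2}\rho^{1-\theta}\sigma^{(\theta-1-iy)/2}.
$$
Note that $\operatorname{tr}\rho G_y=\operatorname{tr}\sigma H_y=1$.

**Theorem 3.1.** Let $R$ and $S$ be compact convex sets of invertible states, and let $\rho\in R$ and $\sigma\in S$ be distinct. Then $D^*(R,S)=D^*(\rho,\sigma)$ if and only if
$$
\operatorname{tr}\rho'G_y\le1\quad\text{and}\quad\operatorname{tr}\sigma'H_y\le1
\qquad\text{for all }\rho'\in R,\ \sigma'\in S,\ y\in\mathbb R.
\tag{9}
$$

**Remark 3.** Inequalities of the form (9) were introduced by Beigi, Rubboli and Tomamichel [BRT25], who used them to decide when regularized divergences are additive. Theorem 3.1 is the counterpart for two composite i.i.d. hypotheses.

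Call a convex set of states *smooth* if, within the Hermitian matrices of trace one, it has nonempty interior and a unique supporting hyperplane at each boundary point. A Frobenius ball is an example.

**Corollary 3.** Let $R$ and $S$ be disjoint compact convex sets of invertible states, at least one of them smooth. Let $(\rho,\sigma)$ minimize (1) over $R\times S$. Then $D^*(R,S)=D^*(\rho,\sigma)$ if and only if $\rho\sigma=\sigma\rho$.

## 4 A qubit example

Let $R=\{\rho\}$ and $S=\{\sigma,\sigma'\}$, where
$$
\rho=\frac1{10}\begin{pmatrix}5&4\\4&5\end{pmatrix},\qquad
\sigma=\frac1{10}\begin{pmatrix}9&0\\0&1\end{pmatrix},\qquad
\sigma'=\frac1{10}\begin{pmatrix}9&-1\\-1&1\end{pmatrix}.
$$
For the pair $(\rho,\sigma)$ we have $Q_\theta=Q_{1-\theta}$. Hence the minimizer is $\theta=1/2$, and $Q=4/5$.

The map $\tau\mapsto\operatorname{tr}\rho^{1/2}\tau^{1/2}$ is concave and monotone. Its derivative at $\sigma$ in the direction $\sigma'-\sigma$ is $-1/20$. So it is at most $4/5$ at every mixture $(1-t)\sigma+t\sigma'$. The same holds at every geometric mean, because $\sigma\#_t\sigma'\le(1-t)\sigma+t\sigma'$. Therefore the closest pair and the best geometric mean both give the value $\log(5/4)$.

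On the other hand,
$$
\sigma H_y\sigma=\frac1{80}\begin{pmatrix}54&3\sqrt3\cdot3^{iy}\\3\sqrt3\cdot3^{-iy}&2\end{pmatrix},\qquad
\operatorname{tr}\big((\sigma')^{-1}\sigma H_y\sigma\big)=\frac{72+6\sqrt3\cos(y\log3)}{64}.
$$
At $y=\pi/\log3$ the last expression is less than $1$. Lemma 4 below then gives
$$D^*(R,S)<\log(5/4)=\min_{0\le t\le1}D^*(\rho,\sigma\#_t\sigma').$$

## 5 Proofs of Section 2

In Sections 5.1–5.4 we assume (3), and $C$ denotes a constant depending only on $c$ and $d$. We write $\ell(Z)=\operatorname{tr}Z$ and $N=d^2-1$. We identify $\mathbb A$ isometrically with $\mathbb C^N$ by $Z=I/d+W$, where $\operatorname{tr}W=0$.

We use three known results.

**(F1)** [Hör90, Theorem 4.4.2]. Let $\varphi$ be psh on $\mathbb C^N$. Let $v$ be a $\bar\partial$-closed $(0,1)$-form with $\int|v|^2e^{-\varphi}<\infty$. Then there is $w$ with $\bar\partial w=v$ and
$$\int|w|^2e^{-\varphi}(1+\|W\|^2)^{-2}\,dW\le\int|v|^2e^{-\varphi}\,dW.$$

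**(F2)** A function that is psh near $\hat{\mathcal E}$ has the same maximum on $\hat{\mathcal E}$ as on $\mathcal E$. This is [Hör90, Theorem 4.3.4], applied in an open polynomial polyhedron containing $\hat{\mathcal E}$. It holds for every compact set $\mathcal E$.

**(F3)** [Pol91]. Let $u$ be upper semicontinuous on $\mathbb C^m$. Its largest psh minorant at $Z$ equals $\inf_f\frac1{2\pi}\int_0^{2\pi}u(f(e^{it}))\,dt$, over $f$ holomorphic near the closed unit disc with $f(0)=Z$.

### 5.1 Auxiliary lemmas

**Lemma 1.** We have $\hat{\mathcal E}=\{h\le1\}$, and $\log h$ is psh. Moreover,
$$
h(tZ)=|t|h(Z),\qquad c\|Z\|\le h(Z)\le\min\{a(Z),b(Z)\},\qquad|h(Z)-h(Z')|\le\|Z-Z'\|/c.
$$
Every homogeneous polynomial $p$ of degree $m\ge1$ satisfies
$$
|p(Z)|\le h(Z)^m\max_{\mathcal E}|p|.
\tag{10}
$$

*Proof.* Let $\tilde h(Z)$ be the supremum of $|p(Z)|^{1/\deg p}$ over nonconstant homogeneous $p$ with $\max_{\mathcal E}|p|\le1$. Clearly $\tilde h\le1$ on $\hat{\mathcal E}$.

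Conversely, suppose $\tilde h(Z)\le1$, and let $P$ be a polynomial with $\max_{\mathcal E}|P|\le1$. The set $\mathcal E$ is invariant under multiplication by $e^{it}$, so each homogeneous part of $P$ is bounded by $1$ on $\mathcal E$. Hence $|P(Z)|\le1+\deg P$. Applying this to $P^k$ and taking $k$th roots gives $|P(Z)|\le1$.

Thus $\hat{\mathcal E}=\{\tilde h\le1\}$ and $h=\tilde h$. This gives homogeneity, (10), and $h\le\min(a,b)$. Since $\mathcal E$ lies in the ball of radius $1/c$, linear forms give $h(Z)\ge c\|Z\|$.

Each ellipsoid in $\mathcal E$ is convex and contains the ball of radius $c$. Hence $\mathcal E+V\subset(1+\|V\|/c)\mathcal E$ for every matrix $V$. Applying the definition of the hull to $P(\cdot+V)$ gives $\hat{\mathcal E}+V\subset(1+\|V\|/c)\hat{\mathcal E}$. By homogeneity, $h(Z+V)\le h(Z)+\|V\|/c$.

Finally, $\log h$ is upper semicontinuous and is a supremum of psh functions, so it is psh. ∎

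For an operator $X$ on $(\mathbb C^d)^{\otimes n}$, let $p_X(Z)=\operatorname{tr}(XZ^{\otimes n})$. In particular, $p_I=\ell^n$. Put $N_n=\binom{n+N}{n}\le Cn^N$.

**Lemma 2.** The map $X\mapsto p_X$ is a linear bijection from the permutation invariant operators onto the homogeneous polynomials of degree $n$. If $U$ is uniform on the unit sphere of $\mathbb C^{d\times d}$, then for such $X$,
$$
\|(\rho^{1/2})^{\otimes n}X\|^2=N_n\,\mathbb E|p_X(U\rho^{1/2})|^2,\qquad
\|X(\sigma^{1/2})^{\otimes n}\|^2=N_n\,\mathbb E|p_X(\sigma^{1/2}U)|^2.
$$

*Proof.* The permutation invariant operators form the symmetric subspace of $(\mathbb C^{d\times d})^{\otimes n}$, which has dimension $N_n$. We have $p_X(Z)=\langle X^*,Z^{\otimes n}\rangle$. The average of the rank-one projections onto $U^{\otimes n}$ is $1/N_n$ times the projection onto this subspace. Hence $\|X\|^2=N_n\mathbb E|p_X(U)|^2$, and the map is a bijection by counting dimensions. Now apply this identity to $(\rho^{1/2})^{\otimes n}X$ and to $X(\sigma^{1/2})^{\otimes n}$. ∎

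For arbitrary operators $X$ and $Y$, define
$$
\Delta(X,Y)=\max_{\rho\in R}\|(\rho^{1/2})^{\otimes n}X\|^2+\max_{\sigma\in S}\|Y(\sigma^{1/2})^{\otimes n}\|^2.
$$
For positive matrices $A$ and $B$ with orthonormal eigenpairs $(\lambda_i,u_i)$ and $(\mu_j,v_j)$, define
$$\nu(A,B)=\sum_{i,j}\min(\lambda_i,\mu_j)\,|\langle u_i,v_j\rangle|^2.$$

**Lemma 3.** Suppose $X+Y=I$. If $A\in\operatorname{conv}\{\rho^{\otimes n}:\rho\in R\}$ and $B\in\operatorname{conv}\{\sigma^{\otimes n}:\sigma\in S\}$, then $\nu(A,B)\le2\Delta(X,Y)$. Moreover, $e_n(R,S)\le Cn\,\Delta(X,Y)$.

*Proof.* Since $\langle u_i,v_j\rangle=\langle u_i,Xv_j\rangle+\langle u_i,Yv_j\rangle$,
$$
\nu(A,B)\le2\sum_{i,j}\big(\lambda_i|\langle u_i,Xv_j\rangle|^2+\mu_j|\langle u_i,Yv_j\rangle|^2\big)
=2\operatorname{tr}AXX^*+2\operatorname{tr}BY^*Y\le2\Delta(X,Y).
$$

By the minimax theorem, $e_n$ is the maximum over such $A$ and $B$ of
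$$\min_T\{\operatorname{tr}A(I-T)+\operatorname{tr}BT\}=\operatorname{tr}A-\operatorname{tr}(A-B)_+.$$
It remains to bound this by $Cn\,\nu(A,B)$. Let $\phi_s(x)=x/(x+s)$, which is operator monotone, and set
$$k(A,B)=\int_0^\infty\operatorname{tr}\phi_s(A)\phi_s(B)\,ds.$$
Then $k$ is monotone in each argument, and $k(A,A)=\operatorname{tr}A$.

The matrix $J=B+(A-B)_+$ dominates both $A$ and $B$. Hence $\operatorname{tr}[(\phi_s(J)-\phi_s(A))(\phi_s(J)-\phi_s(B))]\ge0$. Integrating in $s$ gives
$$
k(A,B)\ge k(A,J)+k(J,B)-k(J,J)\ge\operatorname{tr}A+\operatorname{tr}B-\operatorname{tr}J=\operatorname{tr}A-\operatorname{tr}(A-B)_+.
$$
On the other hand,
$$
\int_0^\infty\phi_s(\lambda)\phi_s(\mu)\,ds=\frac{\lambda\mu\log(\lambda/\mu)}{\lambda-\mu}\le\min(\lambda,\mu)\big(1+|\log(\lambda/\mu)|\big).
$$
All eigenvalues of $A$ and $B$ lie in $[c^{2n},c^{-2n}]$. Therefore $k(A,B)\le Cn\,\nu(A,B)$. ∎

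### 5.2 Proof of Theorem 2.2

Let $u$ be the largest psh minorant of $\log\min(a,b)$. By Lemma 1, $u\ge\log h$. By scale invariance, $u(tZ)=u(Z)+\log|t|$. Since $u\le0$ on $\mathcal E$, (F2) gives $u\le0$ on $\hat{\mathcal E}=\{h\le1\}$. Hence $u=\log h$, and (4) follows from (F3).

Let $M$ be the infimum over paths in (5). We show that $M=1/\kappa$.

If the maximum along $\gamma$ equals $M'$, then $\gamma/M'$ joins $\mathcal E_0$ to $\mathcal E_1$ inside $\hat{\mathcal E}$ and has trace $1/M'$. Hence $\kappa\ge1/M$.

Conversely, take a connected set as in (2), with $r>0$. Its image under $Z\mapsto Z/\operatorname{tr}Z$ is a connected subset of $\mathbb A\cap\{h\le1/r\}$ that meets $\{a\le1/r\}$ and $\{b\le1/r\}$. For every $\varepsilon>0$, this image lies in one component of the open set $\mathbb A\cap\{h<1/r+\varepsilon\}$. That component is path connected, so $M\le1/r$. ∎

We keep the notation $M=1/\kappa$. On $\mathbb A$ we have $h\ge c/\sqrt d$, and the constant path $I/d$ gives $M\le1/(c\sqrt d)$. Thus $C^{-1}\le M\le C$.

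### 5.3 Proof of the lower bound in Theorem 2.1(b)

Let $T$ be an optimal test. Averaging over permutations does not change its errors, so we may take it permutation invariant. Put $X=I-T$, $Y=T$, $p=p_X$ and $q=p_Y$.

Since $X^2\le X$ and $Y^2\le Y$, both $\|(\rho^{1/2})^{\otimes n}X\|$ and $\|Y(\sigma^{1/2})^{\otimes n}\|$ are at most $\sqrt{e_n}$. By Cauchy–Schwarz,
$$
p+q=\ell^n,\qquad\max_{\mathcal E_0}|p|\le\sqrt{e_n},\qquad\max_{\mathcal E_1}|q|\le\sqrt{e_n}.
\tag{11}
$$
This step does not use (3).

The polynomial $p$ need not be small on $\mathcal E_1$. However, its derivatives along $\mathbb A$ are small on both sets. Let $V$ be traceless. For $Z=U\rho^{1/2}\in\mathcal E_0$,
$$
|\partial_Vp(Z)|=n\Big|\operatorname{tr}\Big((\rho^{1/2})^{\otimes n}X\,\big(V\rho^{-1/2}\otimes U^{\otimes(n-1)}\big)\Big)\Big|\le\frac nc\|V\|\sqrt{e_n}.
$$
The same bound holds for $\partial_Vq$ on $\mathcal E_1$. Since $\partial_V\ell^n=0$, we have $\partial_Vp=-\partial_Vq$. So the bound holds for $\partial_Vp$ on all of $\mathcal E$, and (10) yields
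$$
|\partial_Vp(Z)|\le\frac nc\|V\|\sqrt{e_n}\;h(Z)^{n-1}\qquad\text{for all }Z.
\tag{12}
$$

Choose a path $\gamma$ in (5) whose maximum is at most $M(1+1/n)$. It lies in the ball of radius $2M/c$. Divide $\mathbb A\cong\mathbb R^{2N}$ into closed cubes of diameter $cM/n$. At most $Cn^{2N}$ cubes meet $\gamma$, and their union is connected. This union therefore contains a polygonal path from $\gamma(0)$ to $\gamma(1)$ of length at most $Cn^{2N-1}$. By Lemma 1, $h\le M(1+2/n)$ along it.

We have $p+q=1$ on $\mathbb A$. Use (11) and homogeneity at the two endpoints, and integrate (12) along the polygonal path:
$$
1\le|p(\gamma(0))|+|q(\gamma(1))|+|p(\gamma(1))-p(\gamma(0))|\le Cn^{2N}M^n\sqrt{e_n}.
$$
Hence $e_n\ge C^{-1}n^{-4N}\kappa^{2n}$. ∎

### 5.4 Proof of the upper bound in Theorem 2.1(b)

By Lemma 3, it suffices to construct $X$ and $Y$ with
$$
X+Y=I,\qquad\Delta(X,Y)\le Cn^{d^2+1}M^{-2n}.
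\tag{13}
$$

**A cutoff function.** Let $\Omega=\{Z\in\mathbb A:h(Z)<M\}$. Let $\Omega_1$ be the union of the components of $\Omega$ that meet $\{b<M\}$. Since $h\le b$, the set $\Omega_1$ contains $\mathbb A\cap\{b<M\}$. Also $a\ge M$ on $\Omega_1$, because otherwise some path in $\Omega$ would have value less than $M$ in (5). Define
$$
\chi=\min\{1,\ n(1-h/M)\}\ \text{ on }\Omega_1,\qquad\chi=0\ \text{ on }\mathbb A\setminus\Omega_1.
$$
Since $h=M$ on $\partial\Omega_1$, the function $\chi$ is $Cn$-Lipschitz. It is supported in a ball of radius $C$, and it is locally constant outside $\{(1-1/n)M\le h\le M\}$. Furthermore,
$$
\chi\ne0\ \Longrightarrow\ a\ge M,\qquad\qquad\chi\ne1\ \Longrightarrow\ b\ge(1-1/n)M.
\tag{14}
$$

**Correction to a polynomial.** Apply (F1) with $\varphi=2n\log h$ and $v=\bar\partial\chi$. Since $(1-1/n)^{-2n}\le16$, we obtain $w$ with $\bar\partial w=\bar\partial\chi$ and
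$$
\int_{\mathbb A}|w|^2h^{-2n}(1+\|W\|^2)^{-2}\,dW\le Cn^2M^{-2n}.
\tag{15}
$$
The function $f=\chi-w$ is entire. Since $h\le\|Z\|/c$ and $\chi$ has compact support,
$$\int|f|^2(1+\|W\|^2)^{-n-2}\,dW<\infty.$$
Distinct monomials are orthogonal on spheres. So a monomial of degree $m$ can occur in $f$ only if $m<n+2-N$. In particular, $f$ is a polynomial of degree at most $n$.

Let $p(Z)=\ell(Z)^nf(Z/\ell(Z))$. By Lemma 2, $p=p_X$ for a permutation invariant $X$. Put $Y=I-X$, so that $p_Y=1-f$ on $\mathbb A$.

**The two errors.** Fix $\rho\in R$. Let $U$ be uniform on the unit sphere, and put $Z=U\rho^{1/2}/\operatorname{tr}(U\rho^{1/2})\in\mathbb A$. Then
$$
|p(U\rho^{1/2})|=\frac{|f(Z)|}{\|Z\rho^{-1/2}\|^n}\le\frac{|f(Z)|}{a(Z)^n}.
$$
The law of $Z$ does not change if $U$ is replaced by a standard complex Gaussian matrix. Integrating out the scalar factor shows that its density is a dimensional constant times $(\det\rho)^{-d}\|Z\rho^{-1/2}\|^{-2d^2}$. This is at most $C(1+\|W\|^2)^{-2}$.

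By (14) and $h\le a$,
$$|f|^2a^{-2n}\le2|w|^2h^{-2n}+2M^{-2n}.$$
Lemma 2 and (15) now give
$$\|(\rho^{1/2})^{\otimes n}X\|^2\le CN_nn^2M^{-2n}.$$
In the same way, (14) and $h\le b$ give
$$|1-f|^2b^{-2n}\le2|w|^2h^{-2n}+32M^{-2n}.$$
Taking $Z=\sigma^{1/2}U/\operatorname{tr}(\sigma^{1/2}U)$ yields the same bound for $\|Y(\sigma^{1/2})^{\otimes n}\|^2$. This proves (13). ∎

### 5.5 Proof of Theorem 2.1(a)

We must show that $\limsup_ne_n^{1/(2n)}=\kappa$, without assuming (3).

**Upper bound.** Add $\delta I$ to every member of $R$ and $S$, and mark the resulting objects with a superscript $\delta$. The new sets are faithful, and $e_n\le e_n^\delta$. Part (b) gives $\limsup e_n^{1/(2n)}\le\kappa^\delta$.

Suppose $0<r<\liminf_{\delta\to0}\kappa^\delta$. For small $\delta$, there is a compact connected subset of $\hat{\mathcal E}^\delta\cap\{|\ell|\ge r\}$ that meets $\mathcal E_0^\delta$ and $\mathcal E_1^\delta$. Take a Hausdorff limit of these sets along a sequence $\delta\to0$. The limit is connected.

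The set $\mathcal E_i^\delta$ lies within distance $\sqrt\delta$ of $\mathcal E_i$. So the limit meets $\mathcal E_0$ and $\mathcal E_1$, and by the definition of the hull it lies in $\hat{\mathcal E}\cap\{|\ell|\ge r\}$. Thus $r\le\kappa$, and $\liminf_{\delta\to0}\kappa^\delta\le\kappa$.

**Lower bound.** Suppose $e_n\le r_0^{2n}$ for all large $n$, and let $r>s>r_0>0$. We show that $\kappa\le r$.

Take $p_n$ and $q_n$ as in (11). The polynomial
$$p_{n+1}-\ell p_n=-(q_{n+1}-\ell q_n)$$
is $O(r_0^n)$ on $\mathcal E_0$ and on $\mathcal E_1$, and hence on $\hat{\mathcal E}$. Therefore $f_n=p_n/\ell^n$ converges uniformly on $L=\hat{\mathcal E}\cap\{|\ell|\ge s\}$. The limit $f$ is continuous, equals $0$ on $L\cap\mathcal E_0$, and equals $1$ on $L\cap\mathcal E_1$.

We use Rossi's local maximum principle [Ros60] in the following form. If $\Phi$ is holomorphic near $L$, then $\max_L|\Phi|$ is attained on $L\cap\mathcal E$ or on $L\cap\{|\ell|=s\}$. To verify this, suppose that some $t<\max_L|\Phi|$ exceeds $|\Phi|$ on both sets. Consider the function equal to $\max(|\Phi|,t)$ near the compact set $L\cap\{|\Phi|\ge t\}$ and to $t$ elsewhere. It is psh on a small neighborhood of $\hat{\mathcal E}$, equals $t$ on $\mathcal E$, and exceeds $t$ somewhere on $\hat{\mathcal E}$. This contradicts (F2).

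Apply the principle to $\Phi=\ell^mf_n(1-f_n)$ and let $n\to\infty$. Since $f(1-f)=0$ on $L\cap\mathcal E$,
$$|\ell|^m|f(1-f)|\le s^m\max_L|f(1-f)|\qquad\text{on }L.$$
Letting $m\to\infty$ shows that $f$ takes only the values $0$ and $1$ on $\hat{\mathcal E}\cap\{|\ell|\ge r\}$. So no connected subset of this set meets both $\mathcal E_0$ and $\mathcal E_1$. Hence $\kappa\le r$. ∎

## 6 Proofs of Section 3

### 6.1 Proof of Corollary 1

For $k\ne l$ we have $T_k\le I-T_l$. Hence $e_n(R_1,\dots,R_K)\ge e_n(R_k,R_l)$, and the lower bound follows from Theorem 2.1(b).

For the upper bound, the minimax theorem reduces the problem to fixed mixtures $A_k\in\operatorname{conv}\{\rho^{\otimes n}:\rho\in R_k\}$. We use [Li16, Theorem 2]: if each $A_k$ has at most $m$ distinct eigenvalues, then
$$
\min_{T_1,\dots,T_K}\sum_k\operatorname{tr}A_k(I-T_k)\le C_0K^2m^2\sum_{k<l}\nu(A_k,A_l)
$$
for an absolute constant $C_0$.

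All powers of $A_k$ are permutation invariant, so they lie in a space of dimension $N_n$. We may therefore take $m=N_n$. By Lemma 3 and (13), $\nu(A_k,A_l)\le Cn^{d^2+1}e^{-nD^*(R_k,R_l)}$. ∎

### 6.2 Proof of Corollary 2

(a) We have $e_n(e^rR,e^sS)=\min_T\{e^{nr}\alpha_n(T)+e^{ns}\beta_n(T)\}$. Apply Theorem 2.1(a).

(b) If $\kappa(R,e^sS)<1$, the same identity provides tests with $\alpha_n\to0$ and $\beta_n\le e^{-ns}$ for large $n$.

Conversely, suppose that such tests exist for some $s\ge0$. Fix $\varepsilon\in(0,1/2)$, and take $m$ large with $\alpha_m\le\varepsilon$ and $\beta_m\le e^{-ms}$. Apply this test to $k=\lfloor n/m\rfloor$ disjoint blocks, and accept $R$ if at least $(1-2\varepsilon)k$ blocks do. Hoeffding's inequality and a union bound give
$$\alpha_n\le e^{-2\varepsilon^2k},\qquad\beta_n\le2^ke^{-ms(1-2\varepsilon)k}.$$
By Theorem 2.1(a), $\kappa(R,e^{s'}S)<1$ for every $s'<(1-2\varepsilon)s-(\log2)/m$. Let $m\to\infty$ and then $\varepsilon\to0$.

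(c) If $\bar\rho\in\operatorname{conv}R$, then $\bar\rho^{\otimes n}$ is a mixture of products of members of $R$, and similarly for $S$. So the minimax error is at least $e_n(\operatorname{conv}R,\operatorname{conv}S)$.

For the reverse bound, use a permutation invariant optimal test for the convex hulls. Given $\delta>0$, choose a finite set $R'\subset R$ such that every $\rho\in R$ satisfies $\rho\le(1+\delta)\rho'$ for some $\rho'\in R'$. Let $\rho_1',\dots,\rho_n'\in R'$ have average $\bar\rho$. By the method of types, the symmetrization of $\rho_1'\otimes\dots\otimes\rho_n'$ is at most $(n+1)^{|R'|}\bar\rho^{\otimes n}$. So varying the state increases $\alpha_n$ by a factor of at most $(1+\delta)^n(n+1)^{|R'|}$. The same argument applies to $\beta_n$. Let $\delta\to0$. ∎

### 6.3 Proof of Theorem 3.1

We use the notation of Section 3.2. The following lemma does not require convexity.

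**Lemma 4.** Assume (3), and let $\rho\in R$ and $\sigma\in S$ be distinct states. Suppose that for some $y\in\mathbb R$, either $\operatorname{tr}((\rho')^{-1}\rho G_y\rho)<1$ for some $\rho'\in R$, or $\operatorname{tr}((\sigma')^{-1}\sigma H_y\sigma)<1$ for some $\sigma'\in S$. Then $D^*(R,S)<D^*(\rho,\sigma)$.

*Proof.* Let $F=F_\theta$ be the map (6) at the minimizing $\theta$. Direct computation gives
$$
F(iy)^*F(iy)=Q^{-1}\rho G_y\rho,\qquad F(1+iy)F(1+iy)^*=Q^{-1}\sigma H_y\sigma.
$$
The hypothesis therefore gives $h\circ F<Q^{-1/2}$ at one boundary point of the strip $0\le\operatorname{Re}z\le1$. By continuity, this holds on a boundary interval. On the whole boundary, $h\circ F\le Q^{-1/2}$.

The function $\log h\circ F$ is bounded and subharmonic, and the Poisson kernel of the strip is strictly positive. Hence $h(\gamma(\theta))<Q^{-1/2}$.

For $t\ne\theta$, (7) gives $h(\gamma(t))\le Q_t^{-1/2}<Q^{-1/2}$. By compactness, $\max_th(\gamma(t))<Q^{-1/2}$. The two endpoint terms in (5) are at most $1<Q^{-1/2}$. The lemma follows from (5). ∎

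**Necessity.** Suppose $\operatorname{tr}\sigma'H_y>1$ for some $\sigma'\in S$ and some $y$. By convexity, $\sigma_\varepsilon=\sigma+\varepsilon(\sigma'-\sigma)$ belongs to $S$. For small $\varepsilon>0$,
$$
\operatorname{tr}(\sigma_\varepsilon^{-1}\sigma H_y\sigma)=1-\varepsilon(\operatorname{tr}\sigma'H_y-1)+O(\varepsilon^2)<1.
$$
Lemma 4 gives $D^*(R,S)<D^*(\rho,\sigma)$. The case $\operatorname{tr}\rho'G_y>1$ is the same.

**Sufficiency.** Let $\Gamma(z)=(\rho^z\sigma^{-z})^{\otimes n}$. With both lines oriented upward, define
$$
X=-\frac1{2\pi i}\int_{\operatorname{Re}z=-\theta/2}\Gamma(z)\frac{e^{z^2}}z\,dz,\qquad
Y=\frac1{2\pi i}\int_{\operatorname{Re}z=(1-\theta)/2}\Gamma(z)\frac{e^{z^2}}z\,dz.
$$
By the residue theorem, $X+Y=\Gamma(0)=I$. For $\rho'\in R$ and $\sigma'\in S$,
$$
\begin{aligned}
\big\|(\rho'^{1/2})^{\otimes n}\,\Gamma\big(\tfrac{-\theta+iy}2\big)\big\|^2&=(Q\operatorname{tr}\rho'G_y)^n,\\
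\big\|\Gamma\big(\tfrac{1-\theta+iy}2\big)\,(\sigma'^{1/2})^{\otimes n}\big\|^2&=(Q\operatorname{tr}\sigma'H_y)^n.
\end{aligned}
$$
Under (9), both are at most $Q^n$. The function $|e^{z^2}/z|$ is integrable on both lines, so $\Delta(X,Y)=O(Q^n)$. Lemma 3 gives $e_n=O(nQ^n)$. Hence $D^*(R,S)\ge D^*(\rho,\sigma)$, and (8) is the reverse inequality. ∎

### 6.4 Proof of Corollary 3

Suppose that equality holds and that $S$ is smooth; the other case is symmetric. By (9), the linear functional $\sigma'\mapsto\operatorname{tr}\sigma'H_y$ is maximized over $S$ at $\sigma$.

The matrices $H_y=\sigma^{iy/2}H_0\sigma^{-iy/2}$ are unitarily equivalent. So they have the same trace, and their traceless parts have the same norm. These traceless parts are either all zero or all outer normals to $S$ at $\sigma$. By smoothness they coincide. Thus $H_y=H_0$ for all $y$, so $\sigma$ commutes with $H_0$. Since $\rho^{1-\theta}=Q\,\sigma^{(1-\theta)/2}H_0\,\sigma^{(1-\theta)/2}$, the state $\sigma$ commutes with $\rho$.

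Conversely, suppose that $\rho$ and $\sigma$ commute. Then $H_y=Q^{-1}\sigma^{\theta-1}\rho^{1-\theta}$ for all $y$. Fix $\sigma'\in S$ and let $\sigma_\varepsilon=\sigma+\varepsilon(\sigma'-\sigma)$. Because the minimizer $\theta$ is unique, the right derivative of $\min_t\operatorname{tr}\rho^{1-t}\sigma_\varepsilon^t$ at $\varepsilon=0$ is the derivative at $t=\theta$. In a common eigenbasis of $\rho$ and $\sigma$, this equals
$$\theta Q\,(\operatorname{tr}\sigma'H_0-1).$$
It is nonpositive, because $(\rho,\sigma)$ minimizes (1) over $R\times S$. The same argument gives $\operatorname{tr}\rho'G_y\le1$ for all $\rho'\in R$. Thus (9) holds, and Theorem 3.1 applies. ∎

## References

[ACM+07] K. Audenaert, J. Calsamiglia, R. Muñoz-Tapia, E. Bagan, Ll. Masanes, A. Acín and F. Verstraete. Discriminating states: the quantum Chernoff bound. *Phys. Rev. Lett.* 98 (2007).

[AM14] K. Audenaert and M. Mosonyi. Upper bounds on the error probabilities and asymptotic error exponents in quantum multiple state discrimination. *J. Math. Phys.* 55 (2014).

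[BBH21] M. Berta, F. Brandão and C. Hirche. On composite quantum hypothesis testing. *Comm. Math. Phys.* 385 (2021).

[BRT25] S. Beigi, R. Rubboli and M. Tomamichel. Additivity of quantum relative entropies as a single-copy criterion. Preprint, 2025.

[Che52] H. Chernoff. A measure of asymptotic efficiency for tests of a hypothesis based on the sum of observations. *Ann. Math. Statist.* 23 (1952).

[CKR09] M. Christandl, R. König and R. Renner. Postselection technique for quantum channels with applications to quantum cryptography. *Phys. Rev. Lett.* 102 (2009).

[CL26] H.-C. Cheng and P.-C. Liu. Multiple quantum hypothesis testing: one-shot pairwise bounds and sharp asymptotics. Preprint, 2026.

[FH25] K. Fang and M. Hayashi. Error exponents of quantum state discrimination with composite correlated hypotheses. Preprint, 2025.

[FMVW25] P. Frenkel, M. Mosonyi, P. Vrana and M. Weiner. Error bounds for composite quantum hypothesis testing and a new characterization of the weighted Kubo–Ando geometric means. Preprint, 2025.

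[HMH09] F. Hiai, M. Mosonyi and M. Hayashi. Quantum hypothesis testing with group symmetry. *J. Math. Phys.* 50 (2009).

[Hör90] L. Hörmander. *An Introduction to Complex Analysis in Several Variables*, 3rd ed. North-Holland, 1990.

[JOPP12] V. Jakšić, Y. Ogata, Y. Pautrat and C.-A. Pillet. Entropic fluctuations in quantum statistical mechanics: an introduction. In *Quantum Theory from Small to Large Scales*, Oxford University Press, 2012.

[Lev06] N. Levenberg. Approximation in $\mathbb C^N$. *Surveys in Approximation Theory* 2 (2006).

[Li16] K. Li. Discriminating quantum states: the multiple Chernoff distance. *Ann. Statist.* 44 (2016).

[MSW22] M. Mosonyi, Z. Szilágyi and M. Weiner. On the error exponents of binary state discrimination with composite hypotheses. *IEEE Trans. Inform. Theory* 68 (2022).

[NS09] M. Nussbaum and A. Szkoła. The Chernoff lower bound for symmetric quantum hypothesis testing. *Ann. Statist.* 37 (2009).

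[Pol91] E. Poletsky. Plurisubharmonic functions as solutions of variational problems. *Proc. Sympos. Pure Math.* 52, Part 1 (1991).

[Ros60] H. Rossi. The local maximum modulus principle. *Ann. of Math.* 72 (1960).

[ZL18] Z. Zhou and P. Li. Non-asymptotic Chernoff lower bound and its application to community detection in stochastic block model. arXiv:1812.11269, 2018.
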